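\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\bf Noncollapsed manifolds of almost nonnegative Ricci curvature
that do not fiber over the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every dimension $n\ge 4$ we construct closed manifolds with positive
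first Betti number that have almost nonnegative Ricci curvature, bounded
diameter and volume bounded from below, and none of whose finite covers
fibers over the circle. Thus a lower volume bound does not make Yamaguchi's
fibration theorem true for Ricci curvature, nor does it force the existence
of a metric of nonnegative Ricci curvature.
\end{abstract}

\section{Introduction}
By Bochner's theorem, every harmonic $1$-form on a closed manifold $M$ with
$\Ric\ge 0$ is parallel, so that $M$ fibers over a torus of dimension
$b_1(M)$. J.~Cheeger and D.~Gromoll~\cite{CG} proved more: up to a finite
cover, $M$ splits smoothly into a torus and a simply-connected factor.

Much work has gone into deciding whether these conclusions are stable.
Normalize the metric by $\diam(M)\le 1$. T.~Yamaguchi~\cite{Y2} showed that
if $\sec\ge-\eps(n)$, then a finite cover of $M$ fibers over a
$b_1(M)$-torus. If $\Ric\ge-\eps$, then $M$ fibers over such a torus
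provided $\eps$ is small in terms of a two-sided bound on the sectional
curvature~\cite{Y1}. H.~Huang, X.-T.~Huang, J.~Wang and X.~Zhu~\cite{HHWZ}
recently proved that a lower bound suffices. Product decompositions under
bounds on sectional curvature or injectivity radius were studied
in~\cite{SW, Cai}. Some extra hypothesis is necessary: for $n\ge 4$ and
$1\le k\le n-1$, M.~Anderson~\cite{And} found closed $n$-manifolds with
$b_1=k$ and $|\Ric|\to 0$, no cover of which fibers over the circle.

Anderson's examples collapse. This leaves the question whether the fibration
exists under the weakest hypothesis that excludes collapse, namely when
\begin{equation}\label{class}
\Ric\ge-\eps,\qquad \diam\le 1,\qquad \vol\ge v,
\end{equation}
with $\eps$ small in terms of $n$ and $v$. More strongly, one may ask
whether such a manifold carries a metric with $\Ric\ge 0$. There is some
evidence for this. The fundamental group is virtually abelian~\cite{Yun},
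M.~Simon~\cite{Sim} gave a positive answer in dimension $3$, and the
analogous statement for the curvature operator holds in all
dimensions~\cite{BCW}. As far as we know, both questions have been open for
$n\ge 4$.

We say that a closed manifold has {\it noncollapsed almost nonnegative Ricci
curvature} if, for some $v>0$ and every $\eps>0$, it admits a metric
satisfying (\ref{class}). Our main result answers both questions in the
negative (a more general statement is given in~\ref{tech}).

\begin{thm}\label{main}
Let $n\ge 4$ and $1\le k\le n-2$. There exist $v=v(n)>0$ and infinitely many
homotopy types of closed $n$-manifolds $M$ with $\pi_1(M)\cong\Z^k$ such
that $M$ admits a metric satisfying {\rm(\ref{class})} for every $\eps>0$,
and no finite cover of $M$ fibers over the circle.
\end{thm}

The simplest examples are $(S^1\times S^3)\#\CP^2$ and
$(T^2\times S^2)\#\CP^2$. Bochner's theorem immediately gives the following.

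\begin{cor}\label{no ric}
In each dimension $n\ge 4$ there are closed manifolds of noncollapsed almost
nonnegative Ricci curvature that admit no metric with $\Ric\ge 0$.
\end{cor}

The range of $n$ and $k$ in~\ref{main} cannot be enlarged, so the fibration
problem is settled in all cases.

\begin{cor}\label{sharp}
For $n\ge 2$ and $1\le k\le n$ the following are equivalent:

{\rm(i)} for each $v>0$ there is $\eps>0$ such that every closed
$n$-manifold with $b_1=k$ satisfying {\rm(\ref{class})} fibers over $T^k$;

{\rm(ii)} $n\le 3$ or $k\ge n-1$.
\end{cor}

Even when the fibration exists, it need not become trivial in a finite
cover. This follows from a second construction (see~\ref{shear}).

\begin{thm}\label{bundles}
Let $k\ge 1$, $p\ge 3$, $q\ge 2$, and let $\xi$ be a vector bundle of rank
$q+1$ over $T^k\times S^p$ that is trivial over $T^k\times\{\text{point}\}$.
Then the sphere bundle of $\xi$ has noncollapsed almost nonnegative Ricci
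curvature.
\end{thm}

Both constructions create a great deal of positive Ricci curvature on small
sets, and they say nothing about the following.

\begin{quest}
Does a closed $n$-manifold with $|\Ric|\le\eps(n,v)$, $\diam\le 1$ and
$\vol\ge v$ fiber over a torus of dimension $b_1$?
\end{quest}

The proof of~\ref{main} follows the scheme by which G.~Perelman~\cite{Per}
produced positively Ricci curved manifolds of large volume and large Betti
numbers (see also~\cite{Men}). One removes a ball from an ambient space and
attaches a ``core'' by means of a ``neck''. Perelman's ambient space is a
positively curved sphere, whereas ours must have flat directions. We take
$T^k\times S^m$, where near one pole $S^m$ turns from Euclidean space into a
narrow cone very slowly, over a large range of scales. A geodesic sphere
centered over this pole then has two properties. Its volume is small
compared with that of a Euclidean sphere of the same radius. On the other
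hand, this sphere and all smaller concentric ones are almost umbilic, and
their sectional curvatures are bounded below almost as in Euclidean space.
The smaller spheres provide a path to the round metric, and normalizing the
volume along the path only improves the curvature bound. The method of
T.~Colding and A.~Naber~\cite{CN} converts this path into a neck whose inner
end is a narrow round cone, and a core fits into that end. The neck fails to
match the ambient space only by an arbitrarily small error, which is removed
by a conformal change.

The paper is organized as follows. The ambient metric is described in
section~\ref{sec: ambient}, and the neck in section~\ref{sec: neck}.
Section~\ref{sec: seams} contains the gluing lemma. Theorem~\ref{main} and
Corollary~\ref{sharp} are proved in section~\ref{sec: sums}, and
Theorem~\ref{bundles} in section~\ref{sec: bundles}. The Appendix treats the
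case $b_1\ge n-1$.

\section{Choosing the ambient metric}
\label{sec: ambient}
All closed manifolds are assumed connected, and $ds_j^2$ denotes the unit
round metric on $S^j$. Second fundamental forms of boundaries are taken with
respect to the outward normal, with the sign for which the Euclidean unit
ball has principal curvatures $1$.

Fix integers $k\ge 1$, $m\ge 2$, put $n=k+m$, and fix
$\theta\in(0,\frac14)$. Given $\delta\in(0,\frac14)$, define $\rho>0$ by
$(1+\rho^{-2})^{-\delta/2}=\theta$, and let
\begin{equation}\label{b}
b(r)=r\Big(1+\frac{r^2}{\rho^2}\Big)^{-\delta/2}
=\theta r\Big(\frac{\rho^2+r^2}{\rho^2+1}\Big)^{-\delta/2}.
\end{equation}
The function $b$ is smooth and odd. Writing $z=(1+r^2/\rho^2)^{-1/2}$, we
have $b'=(1-\delta)z^\delta+\delta z^{\delta+2}$. Hence $b'(0)=1$, and for
$r>0$
\begin{equation}\label{b ineq}
b''\le 0,\qquad 0<b'\le 1,\qquad 1-\delta\le\frac{rb'}{b}\le 1.
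\end{equation}
As $\delta\to 0$ we have $\rho\to 0$, and by (\ref{b}) the function $b$
converges to $\theta r$ smoothly on compact subsets of $(0,\infty)$.

Fix a smooth concave function $b_\infty$ on $[0,4]$ that equals $\theta r$
on $[0,3]$ and $4-r$ near $4$. Using a cutoff function independent of
$\delta$, interpolate on $[2,3]$ to get a function $\hat b$ that equals $b$
on $[0,2]$ and $b_\infty$ on $[3,4]$. Then
\[
g_\delta=dr^2+\hat b(r)^2ds_{m-1}^2
\]
is a smooth metric on $S^m$ of diameter at most $4$. Call the point $r=0$
the {\it pole}. The metric has $\sec\ge 0$ outside $\{2\le r\le 3\}$, and on
this set it converges smoothly to a metric with $\sec\ge0$. Therefore
\begin{equation}\label{ric sphere}
\Ric(g_\delta)\ge -o(1)\quad\text{as }\delta\to 0.
\end{equation}
On $\{3\le r\le 4\}$ the metric does not depend on $\delta$.

Now consider the metric $g=dx^2+dr^2+b(r)^2ds^2_{m-1}$ on
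$\R^k\times\R^m$, and let $R=(|x|^2+r^2)^{1/2}$ be the distance to the
origin. The function $R^2$ is smooth, and
\[
\Hess\frac{R^2}{2}=dx^2+dr^2+\frac{rb'}{b}\,b^2ds_{m-1}^2 .
\]
Thus (\ref{b ineq}) gives
\begin{equation}\label{hess}
(1-\delta)\,g\le\Hess\frac{R^2}{2}\le g.
\end{equation}
For $t>0$ identify $\{R=t\}$ with $S^{n-1}$ by dilation, and write its
induced metric as $t^2h_t$.

\begin{lem}\label{spheres}
The family $h_t$ extends smoothly to $t=0$ by $h_0=ds^2_{n-1}$, and has the
following properties.

{\rm(i)} The principal curvatures of the boundary of $\{R\le t\}$ lie in
$[(1-\delta)/t,\,1/t]$, and $\sec(h_t)\ge(1-\delta)^2$.

{\rm(ii)} If $t'\le t$, then $h_t\le h_{t'}$.

{\rm(iii)} For fixed $t>0$ we have
$\vol(h_t)/\vol(h_0)\to\theta^{m-1}$ as $\delta\to 0$.
\end{lem}

\begin{proof}
The metric $h_t$ is the restriction to the unit sphere of
\[
dx^2+dr^2+b_t(r)^2ds^2_{m-1},\qquad
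b_t(r)=\frac{b(tr)}{t}=r\Big(1+\frac{t^2r^2}{\rho^2}\Big)^{-\delta/2}.
\]
This gives the extension to $t=0$, as well as (ii). The first claim in (i)
follows from (\ref{hess}). The second follows from the first and the Gauss
equation, because $\sec(g)\ge 0$ by (\ref{b ineq}). Finally, the volume
density of $h_t$ with respect to $h_0$ is $(b_t(r)/r)^{m-1}$. It is at most
$1$, and tends to $\theta^{m-1}$ wherever $r>0$. Now (iii) follows by
dominated convergence.
\end{proof}

\section{Building the neck}
\label{sec: neck}
Let $g_r$ be a family of metrics on a closed manifold $\Sigma$ of dimension
$d\ge 2$. Put $S=\frac12g_r^{-1}g_r'$, where the prime stands for
$\partial/\partial r$. For $X,Y$ tangent to $\Sigma$, the Ricci tensor of
$dr^2+g_r$ is given by the standard formulas
\begin{align}
\Ric(\partial_r,\partial_r)&=-\tr S'-\tr S^2,\label{rr}\\
\Ric(\partial_r,X)&=(\dv S)(X)-X(\tr S),\label{rx}\\
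\Ric(X,Y)&=\Ric_{g_r}(X,Y)-g_r(S'X,Y)-(\tr S)\,g_r(SX,Y).\label{xx}
\end{align}

The next lemma is a compact version of the construction in~\cite{CN}; a neck
with rotationally symmetric cross-sections appears in~\cite{Per}.

\begin{lem}\label{neck}
Let $\gamma_t$, $t\in[0,1]$, be a smooth family of metrics on $\Sigma$, all
of the same volume, with $\Ric(\gamma_t)>d-1$. Then there are arbitrarily
small $\sigma>0$ for which $\Sigma\times[0,1]$ has a metric with $\Ric>0$
such that

{\rm(i)} the inner boundary $\Sigma\times\{0\}$ has metric
$\sigma^2\gamma_0$ and principal curvatures $>-2/\sigma$;

{\rm(ii)} the outer boundary $\Sigma\times\{1\}$ has principal curvatures
$>1$, and is isometric to $(\Sigma,\gamma_1)$ by a diffeomorphism isotopic
to the identity;

{\rm(iii)} every point is within distance $1$ of the outer boundary.
\end{lem}

\begin{proof}
By Moser's theorem~\cite{Mos}, after pulling back by an isotopy that starts
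at the identity, we may assume that all $\gamma_t$ have the same volume
density. Choose $\eta\in(0,\frac12)$ so that
$\Ric(\gamma_t)>(d-1)(1+2\eta)^2$ for all $t$. Fix a smooth function
$\chi\colon[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. For
$L>1$ and $r\in[1,e^L]$ put
\[
g_r=f(r)^2\gamma_{\chi(L^{-1}\log r)},\qquad
f(r)=r\Big(1+2\eta-\frac{\eta\log r}{L}\Big).
\]
Then
\[
r<f<2r,\qquad 1<f'<1+2\eta,\qquad f''=-\frac{\eta}{Lr}.
\]

Write $S=(f'/f)I+E$. Since the volume density of $\gamma_t$ is constant,
$\tr E=0$. Below, $c$ and $C$ denote positive constants independent of $L$
and $r$. The family $\gamma_t$ is compact, so with respect to $g_r$
\[
|E|\le\frac{C}{Lr},\qquad |E'|+|\dv E|\le\frac{C}{Lr^2}.
\]
For a unit vector $X$ tangent to $\Sigma$, formulas (\ref{rr})--(\ref{xx})
now give
\begin{align*}
\Ric(\partial_r,\partial_r)&=-d\,\frac{f''}{f}-\tr E^2
\ \ge\ \frac1{r^2}\Big(\frac{d\eta}{2L}-\frac{C}{L^2}\Big),\\
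|\Ric(\partial_r,X)|&=|(\dv E)(X)|\ \le\ \frac{C}{Lr^2},\\
\Ric(X,X)&\ge\Ric_{g_r}(X,X)-(d-1)\frac{f'^2}{f^2}-\frac{f''}{f}
-\frac{C}{Lr^2}\ \ge\ \frac1{r^2}\Big(c-\frac CL\Big).
\end{align*}
For large $L$ both diagonal terms are positive, and their product is at
least a constant times $L^{-1}r^{-4}$. The square of the mixed term is at
most $C^2L^{-2}r^{-4}$. Hence $\Ric>0$ for large $L$.

Near the two ends $E=0$, so the principal curvatures are $-f'/f>-2/f$ at
$r=1$, and $f'/f>1/f$ at $r=e^L$. Dividing all lengths by $f(e^L)>e^L$, we
obtain (i)--(iii) with $\sigma=f(1)/f(e^L)$, which tends to $0$ as
$L\to\infty$.
\end{proof}

\section{Smoothing the seams}
\label{sec: seams}
The following gluing lemma is due to Perelman~\cite{Per} when $\lambda=0$.
We include a proof because we need it for negative $\lambda$, and with
uniform convergence of the metrics.

\begin{lem}\label{glue}
Let $M_-$, $M_+$ be compact Riemannian manifolds with $\Ric>\lambda$, glued
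by an isometry along a boundary component $\Sigma$. Suppose that the sum of
the two second fundamental forms of $\Sigma$ is positive definite. Then the
continuous metric on the union is a uniform limit of smooth metrics with
$\Ric>\lambda$ that agree with it outside arbitrarily small neighborhoods of
$\Sigma$.
\end{lem}

\begin{proof}
Let $r$ be the signed distance to $\Sigma$, negative on $M_-$. In normal
coordinates the two metrics are $dr^2+g_r^\pm$. Extend both families
smoothly across $r=0$, and write $g_r^+=g_r^--2rQ_r$. Then $Q_0$ is the sum
of the second fundamental forms, so $Q_r$ is positive definite for small
$r$.

Choose a smooth function $\mu$ that vanishes on $(-\infty,-1]$ and whose
second derivative is even, nondecreasing on $[-1,0]$, and of integral $1$.
Then $\mu(s)=s$ for $s\ge 1$, and $0\le\mu'\le 1$. Moreover $\mu'\le\mu''$
for $s\le 0$, and $1-\mu'\le\mu''$ for $s\ge 0$, so that
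$\mu'(1-\mu')\le\mu''$ everywhere. For small $\tau>0$ put
\[
g_r=g_r^--2\tau\mu(r/\tau)\,Q_r,\qquad
A=\mu'(r/\tau),\qquad B=\tau^{-1}\mu''(r/\tau).
\]
The smooth metric $dr^2+g_r$ agrees with the given one for $|r|\ge\tau$. For
$|r|\le\tau$ we have, with errors measured in $C^2(\Sigma)$,
\begin{align*}
g_r&=g_0^-+O(\tau),\\
g_r'&=(1-A)(g^-)'_0+A(g^+)'_0+O(\tau),\\
g_r''&=(1-A)(g^-)''_0+A(g^+)''_0-2BQ_r+O(\tau).
\end{align*}
In (\ref{rr})--(\ref{xx}) the second derivative enters only through
$-\frac12\big(g_r''+(\tr_{g_r}g_r'')\,dr^2\big)$, and the first derivative
enters at most quadratically. If $\Ric^\pm$ are the Ricci tensors of $M_\pm$
at $r=0$, it follows that
\[
\Ric=(1-A)\Ric^-+A\Ric^++B\big(Q_r+(\tr_{g_r}Q_r)\,dr^2\big)
+O\big(A(1-A)\big)+O(\tau).
\]
Since $A(1-A)\le\tau B$, the term containing $B$ dominates the term
$O(A(1-A))$ when $\tau$ is small. The inequalities $\Ric^\pm>\lambda$ are
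strict and $\Sigma$ is compact, so $\Ric>\lambda$ for small $\tau$.
\end{proof}

\section{Metrics on connected sums}
\label{sec: sums}
A closed $n$-manifold $N$ is said to have a {\it core metric} if the
complement $N^\circ$ of the interior of some embedded disk $D^n\subset N$
has a metric with $\Ric>0$ that induces $ds^2_{n-1}$ on $\partial D^n$ and
has positive definite second fundamental form there. We use two published
facts: $\CP^2$ has a core metric~\cite{Per}, and so does
$S^2\times S^{n-2}$ for $n\ge 5$ (see~\cite{Bur}, and~\cite{Rei} for a more
general result).

Theorem~\ref{main} will be deduced from the following statement.

\begin{thm}\label{tech}
Let $N$ be a closed $n$-manifold with a core metric, and let $n=k+m$ with
$k\ge 1$, $m\ge 2$. There is $w=w(N,m)>0$ with the following property. If
$\eps>0$ and $P$ is a closed Riemannian $k$-manifold with $\Ric>-\eps$, then
the connected sum of $P\times S^m$ with any number of copies of $N$ has a
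metric with
\[
\Ric>-\eps,\qquad \diam\le\diam(P)+5,\qquad \vol\ge w\vol(P).
\]
\end{thm}

\begin{proof}
Let $\kappa>0$ be a lower bound for the principal curvatures of
$\partial N^\circ$. Fix $\theta\in(0,\frac14)$ with
\begin{equation}\label{theta}
2\,\theta^{(m-1)/(n-1)}<\kappa,
\end{equation}
and let $2w$ be the volume of $\{3\le r\le 4\}$ in $(S^m,g_\delta)$, which
does not depend on $\delta$. Let $\ell$ be the number of copies of $N$.

First we make $P$ flat near a point (for a flat torus this step is not
needed). In normal coordinates $y$, the metric $g_P$ and the Euclidean
metric $g_E$ agree to first order at the origin. Fix a smooth function
$\zeta\colon\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on
$[2,\infty)$. For small $\tau>0$ put $\psi=\zeta(\log|y|/\log\tau)$, and
replace $g_P$ by $g_E+\psi\,(g_P-g_E)$. The new metric is flat for
$|y|\le\tau^2$ and equals $g_P$ for $|y|\ge\tau$. For $j=1,2$ the $j$th
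derivatives of $\psi$ are $O(|\log\tau|^{-1}|y|^{-j})$. Hence, as
$\tau\to0$, the new metric tends to $g_P$ in $C^1$, and its Ricci tensor is
$\psi\Ric(g_P)+o(1)$. Thus we keep $\Ric>-\eps$, while changing the diameter
and the volume as little as we wish.

Choose points $x_1,\dots,x_\ell$ in the flat region, and $t>0$ with
$(\pi\ell+6)t<\frac12$, such that the balls $B(x_j,2t)$ are disjoint
Euclidean balls. Give $P\times(S^m,g_\delta)$ the product metric, and let
$R_j$ be the distance to the point $(x_j,\text{pole})$. The set
$\{R_j<2t\}$ is isometric to the set $\{R<2t\}$ of
section~\ref{sec: ambient}. From now on $t$ is fixed, and $\delta$ will be
taken small.

Fix a smooth function $\omega$ on $\R$ with $\omega(1)=0$,
$\omega'(1)=-1$, and $\omega=0$ on $[3,\infty)$. Let
$u=\delta\,\omega(R_j^2/t^2)$ on each set $\{R_j<2t\}$, and $u=0$ elsewhere.
By (\ref{hess}), the quantities $|u|$, $|du|$ and $|\Hess u|$ are
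$O(\delta)$, with constants that depend only on $n$, $t$ and $\omega$. The
Ricci tensor of a conformal metric is given by
\[
\Ric(e^{2u}g)=\Ric(g)-(n-2)(\Hess u-du\otimes du)
-\big(\Delta u+(n-2)|du|^2\big)g.
\]
Together with (\ref{ric sphere}), this shows that for small $\delta$ the
product metric multiplied by $e^{2u}$ has $\Ric>-\eps$. Let $W$ be the
complement of the balls $\{R_j<t\}$, with this metric. On $\{R_j=t\}$ we
have $u=0$ and $\partial u/\partial R_j=-2\delta/t$. So
by~\ref{spheres}(i) each boundary component of $W$ has metric $t^2h_t$, and
its principal curvatures are at least
\begin{equation}\label{outside}
-\frac1t+\frac{2\delta}{t}=-\frac{1-2\delta}{t}.
\end{equation}

Next we build a cap for each boundary component. For $s\in[0,1]$ put
\[
\gamma_s=(1-2\delta)^2
\Big(\frac{\vol(h_t)}{\vol(h_{st})}\Big)^{2/(n-1)}h_{st}.
\]
These metrics all have the same volume. By~\ref{spheres}(ii) the ratio of
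volumes in this formula is at most $1$, so~\ref{spheres}(i) gives
$\sec(\gamma_s)\ge(1-\delta)^2/(1-2\delta)^2>1$. The endpoints of the path
are $\gamma_1=(1-2\delta)^2h_t$ and $\gamma_0=\beta^2ds^2_{n-1}$, where
\[
\beta=(1-2\delta)\Big(\frac{\vol(h_t)}{\vol(h_0)}\Big)^{1/(n-1)}.
\]
By~\ref{spheres}(iii) and (\ref{theta}), we have $2\beta<\kappa$ for small
$\delta$.

Fix such a $\delta$ and apply~\ref{neck} to the family $\gamma_s$. The inner
boundary of the neck is a round sphere of radius $\sigma\beta$ with
principal curvatures $>-2/\sigma$. Scale $N^\circ$ so that its boundary has
the same radius. Its principal curvatures are then at least
$\kappa/(\sigma\beta)>2/\sigma$. By~\ref{glue}, the union of $N^\circ$ and
the neck has a smooth metric with $\Ric>0$. Multiply all lengths in this
union by $t/(1-2\delta)$. We get a cap, diffeomorphic to $N^\circ$, whose
boundary is isometric to $t^2h_t$ and has principal curvatures
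$>(1-2\delta)/t$. By~\ref{neck}(iii), if $\sigma$ is small, then every point
of the cap is within $3t$ of its boundary.

In view of (\ref{outside}), Lemma~\ref{glue} lets us attach a cap to each
boundary component of $W$, keeping $\Ric>-\eps$. By~\ref{neck}(ii) the
resulting manifold is the required connected sum. (Either orientation of
each copy of $N$ may be used, since a round sphere has an
orientation-reversing isometry.)

It remains to estimate the volume and the diameter. The set
$P\times\{3\le r\le 4\}$ was affected only by the first step, so the volume
is at least $w\vol(P)$. Two points of $W$ can be joined in $P\times S^m$ by
a path of length at most $\diam(P)+4$, up to an arbitrarily small error. We
reroute this path along the boundary of each removed ball that it meets,
at most once for each ball. Since $h_t\le h_0$, each detour has length at
most $\pi t$. Taking the caps into account, we see that the diameter is at
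most $\diam(P)+4+(\pi\ell+6)t$, up to an arbitrarily small error. This is
less than $\diam(P)+5$.
\end{proof}

\begin{proof}[Proof of~\ref{main}]
Let $N=\CP^2$ if $n=4$, and $N=S^2\times S^{n-2}$ if $n\ge 5$. For
$\ell\ge 1$ let $M_\ell$ be a connected sum of $T^k\times S^{n-k}$ with
$\ell$ copies of $N$. Apply~\ref{tech} to the flat torus $P=\R^k/\Z^k$, and
divide lengths by $\diam(P)+5$. Since $\eps$ was arbitrary, $M_\ell$ has
metrics satisfying (\ref{class}) for every $\eps>0$, with $v$ depending only
on $n$. Clearly $\pi_1(M_\ell)\cong\Z^k$, and $b_2(M_\ell)$ is strictly
increasing in $\ell$.

Suppose that a finite cover $M'$ of $M_\ell$ fibers over the circle. Then
some infinite cyclic cover $M''$ of $M'$ is the product of $\R$ and a closed
manifold, so $H_2(M'';\R)$ is finite-dimensional. On the other hand,
$N^\circ$ is simply-connected, and hence $M''$ contains infinitely many
disjoint copies of $N^\circ$. Their boundaries are spheres of dimension
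$n-1\ge 3$. By the Mayer--Vietoris sequence, the direct sum of their second
homology groups injects into $H_2(M'';\R)$. Since $H_2(N^\circ;\R)\ne 0$,
this is a contradiction.
\end{proof}

\begin{proof}[Proof of~\ref{sharp}]
A manifold that fibers over $T^k$ also fibers over the circle, so (i)
implies (ii) by~\ref{main}. Conversely, assume (ii). By Bochner's theorem it
is enough to show that, for small $\eps$, the manifolds in (i) admit metrics
with $\Ric\ge 0$. For $k\ge n-1$ this follows from~\ref{large b1}. The only
other case is $n=3$, $k=1$. Here we use Simon's theorem~\cite{Sim} that a
closed $3$-manifold satisfying (\ref{class}) with $\eps\le\eps(v)$ admits a
metric with $\Ric\ge 0$.
\end{proof}

\begin{rmk}
Let $\eps\to0$ and $\ell t\to 0$ in the proof of~\ref{tech}, with $P$ a flat
torus. The metrics then converge, in the Gromov--Hausdorff sense, to the
product of $P$ and the nonnegatively curved sphere
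$dr^2+b_\infty^2ds^2_{m-1}$, which has a single cone point. Thus the limit
does split, and the topology that prevents fibering disappears along its
singular set.
\end{rmk}

\section{Metrics on sphere bundles}
\label{sec: bundles}
To prove~\ref{bundles} we confine the twisting of $\xi$ to a small
neighborhood of a cone point. There it is absorbed by the positive curvature
obtained from a decreasing warping function on the torus. Such warping
functions were used by G.~Wei~\cite{Wei}, by A.~Kasue and
T.~Washio~\cite{KW} in the case of Euclidean volume growth, and by
I.~Belegradek and G.~Wei~\cite{BW1, BW2} for nontrivial bundles. The
notation of this section is independent of the previous ones.

\begin{proof}[Proof of~\ref{bundles}]
Write $S^p=\R^p\cup\{\infty\}$, and let $r$ be the radial coordinate on
$\R^p$. Trivialize $\xi$ over $T^k\times\{\frac12\le r\le\infty\}$, and
choose a Euclidean structure and a metric connection on $\xi$ that are the
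product ones there. Fix a flat metric $g_T$ on $T^k$. For $\Lambda\ge 1$,
equip the part of the sphere bundle over $T^k\times\R^p$ with the metric
\[
G_\Lambda=\Lambda^2h(r)^2g_T+dr^2+a(r)^2ds^2_{p-1}+b(r)^2ds_q^2,
\]
where the last term is the metric of the fibers, and the horizontal spaces
of the connection are orthogonal to the fibers. Here
\[
z=(1+r^2)^{-1/8},\qquad h=1+\frac{z}{2k},\qquad
a=r\,\frac{1+qz}{1+q},\qquad b=\sigma\big(1+\tau c(r)\big),
\]
the constants $\sigma,\tau\in(0,\frac13)$ will be chosen below, and $c$ is a
fixed smooth convex function equal to $0$ on $[0,1]$ and to $r-2$ on
$[3,\infty)$. Direct differentiation gives
\[
z'=-\tfrac14rz^9,\qquad z''\le\tfrac5{16}z^9,\qquad
(rz)''\le-\tfrac3{16}rz^9,\qquad r^2z^9\le 1.
\]
It follows that $h'\le0$, $0<a'\le 1$, and
\[
-\frac{a''}{a}\ge\frac{z^9}{8},\qquad
\frac{3}{4r}\le\frac{a'}{a}\le\frac1r,\qquad
0\le\frac{b'}{b}\le\min\Big\{\tau,\frac1r\Big\},\qquad
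0\le\frac{b''}{b}\le\tau c''.
\]

We claim that $\Ric(G_\Lambda)>0$ for suitable $\tau,\sigma$ independent of
$\Lambda$. Suppose first that the connection is the product one everywhere.
Then $G_\Lambda$ is a multiply warped product and its Ricci tensor is
diagonal. Its eigenvalues in the directions of $\partial_r$, $T^k$,
$S^{p-1}$ and $S^q$ are, respectively,
\begin{align*}
\lambda_1&=-k\frac{h''}{h}-(p-1)\frac{a''}{a}-q\frac{b''}{b}
\ \ge\ \frac{3z^9}{32}-q\tau c'',\\
\lambda_2&=-\frac{h''}{h}-\frac{h'}{h}
\Big((k-1)\frac{h'}{h}+(p-1)\frac{a'}{a}+q\frac{b'}{b}\Big)
\ \ge\ \frac{z^9}{2kh}\Big(-\frac5{16}-\frac1{32}+\frac38\Big)>0,\\
\lambda_3&=-\frac{a''}{a}+(p-2)\frac{1-a'^2}{a^2}
-\frac{a'}{a}\Big(k\frac{h'}{h}+q\frac{b'}{b}\Big)
\ \ge\ \frac{z^9}{8}+\frac{1-a'^2}{a^2}-\frac{qb'}{rb},\\
\lambda_4&=-\frac{b''}{b}+(q-1)\frac{1-b'^2}{b^2}
-\frac{b'}{b}\Big(k\frac{h'}{h}+(p-1)\frac{a'}{a}\Big)\\
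&\ge\frac{1-\sigma^2}{\sigma^2(1+r)^2}-\tau c''-\frac{(p-1)b'}{rb}.
\end{align*}
Since $c''$ has compact support, $\lambda_1>0$ for small $\tau$. As
$r\to\infty$, the function $r^2(1-a'^2)/a^2$ tends to $(1+q)^2-1>q$. Hence
$\lambda_3>0$ for $r\ge r_1$, where $r_1$ does not depend on $\tau$ or
$\sigma$. For $r\le r_1$ we have $qb'/(rb)\le q\tau$, because $b'=0$ on
$[0,1]$. So $\lambda_3>0$ everywhere if $\tau$ is small. Fix such a $\tau$.
Then $\lambda_4>0$ for all small $\sigma$.

The actual connection differs from a product only over $\{r\le\frac12\}$.
Over $\{r\le 1\}$ we have $b=\sigma$, so the bundle projection is a
Riemannian submersion with totally geodesic fibers. Its base has Ricci
eigenvalues $\lambda_1,\lambda_2,\lambda_3$, which are bounded below by a
constant $\lambda>0$ independent of $\sigma$ and $\Lambda$. By the formulas
for the canonical variation~\cite[9.70]{Bes}, for unit horizontal $X$ and
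unit vertical $V$,
\[
\Ric(X,X)\ge\lambda-C\sigma^2,\qquad |\Ric(X,V)|\le C\sigma,\qquad
\Ric(V,V)\ge\frac{q-1}{\sigma^2}.
\]
Here $C$ depends only on the dimensions and on bounds for the curvature of
the connection and its first covariant derivative. These bounds are uniform
in $\Lambda\ge 1$. Indeed, after multiplying the flat coordinates on $T^k$
by $\Lambda$, the local expression of the base metric does not depend on
$\Lambda$, while the coefficients of the connection and their derivatives do
not increase. So the claim holds for small $\sigma$, which we now fix.

Put $s=r/\Lambda$. As $\Lambda\to\infty$, the metrics
$\Lambda^{-2}G_\Lambda$ converge smoothly on $\{\frac12\le s\le 1\}$ to
\[
g_T+ds^2+s^2g_Z,\qquad\text{where}\quad
g_Z=(1+q)^{-2}ds^2_{p-1}+(\sigma\tau)^2ds_q^2
\]
is a metric on $Z=S^{p-1}\times S^q$. The limit has $\Ric\ge 0$, that is,
$\Ric(g_Z)\ge\dim Z-1$. Let $f$ be a smooth concave function on $[0,3]$
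equal to $s$ on $[0,1]$ and to $3-s$ on $[2,3]$. Since $|f'|\le 1$, the
metric
\begin{equation}\label{spindle}
g_T+ds^2+f(s)^2g_Z
\end{equation}
on $T^k\times(0,3)\times Z$ has $\Ric\ge 0$. Replace its part
$\{s\le\frac12\}$ by the corresponding part of $\Lambda^{-2}G_\Lambda$, and
interpolate on $\{\frac12\le s\le 1\}$ with a fixed cutoff function. Do the
same at the other end, with $3-s$ in place of $s$ and the trivial bundle in
place of $\xi$. This gives smooth metrics on the sphere bundle of $\xi$ with
$\Ric\ge-o(1)$ as $\Lambda\to\infty$. They all agree with (\ref{spindle}) on
$\{1\le s\le 2\}$, and every point is within distance $1$ of this set. Hence
the volume is bounded below and the diameter is bounded above.
\end{proof}

\begin{ex}\label{shear}
View $S^3$ as the group of unit quaternions, and let $M$ be the mapping
torus of the diffeomorphism $(x,y)\mapsto(x,xy)$ of $S^3\times S^3$. This is
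a linear $S^3$-bundle over $S^1\times S^3$ that is trivial over
$S^1\times\{1\}$, so~\ref{bundles} applies. The monodromy acts on
$H_3(S^3\times S^3;\R)$ by a nontrivial unipotent matrix, and therefore every
finite cover of $M$ has $b_3=1$. If such a cover were the product of a
circle and a simply-connected manifold, the latter would be homotopy
equivalent to $S^3\times S^3$, and we would get $b_3=2$. So the
Cheeger--Gromoll decomposition fails for $M$, although $M$ fibers over the
circle.
\end{ex}

\appendix
\section{Manifolds with large first Betti number}
The case $b_1=n$ is due to Colding and Cheeger--Colding~\cite{Col, CC2}, and
needs no volume bound. The following statement is a routine consequence of
their theory and is presumably known to experts. We prove it to
complete~\ref{sharp}.

\begin{prop}\label{large b1}
For $n\ge 2$ and $v>0$ there is $\eps>0$ such that every closed $n$-manifold
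with $b_1\ge n-1$ satisfying {\rm(\ref{class})} is diffeomorphic to a flat
manifold.
\end{prop}

\begin{proof}
Suppose that $M_i$ are counterexamples with $\eps_i\to 0$. Let $\hat M_i$ be
the cover of $M_i$ whose deck group is $H_1(M_i;\Z)$ modulo torsion. The
Dirichlet domain of a point $x\in\hat M_i$ has volume at least $v$ and lies
in the closed unit ball about $x$. This has two consequences.

First, suppose that a nontrivial deck transformation $\gamma$ moves $x$ by
$d\le 1$. The translates of the domain by $\gamma^j$, $0\le j\le 1/d$, have
disjoint interiors and lie in the closed ball of radius $2$ about $x$. By
Bishop's inequality, $d\ge c(n)v$. Thus the covering map is an isometry on
balls of a fixed radius.

Second, the deck group is generated by elements that move $x$ by at most
$3$, and $n-1$ of them are linearly independent. Hence
\begin{equation}\label{growth}
\vol B\big(x,\,3(n-1)j+1\big)\ge v\,j^{\,n-1}\qquad\text{for all integers }
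j\ge 1.
\end{equation}

After passing to a subsequence, $M_i$ converges to a space $X$, and
$\hat M_i$ converges to a pointed space $Y$ with cocompact isometry group.
By the splitting theorem for limit spaces~\cite{CC1} and the argument
of~\cite{CG}, we have $Y=\R^l\times K$ with $K$ compact. Volumes of balls
converge to Hausdorff measures~\cite[5.9]{CC2}, so (\ref{growth}) gives
$l\ge n-1$. If $l=n$, then $K$ is a point. If $l=n-1$, then $K$ is an
$\mathrm{RCD}(0,1)$ space~\cite{Gig}, and hence an interval or a
circle~\cite{KL}. An interval is impossible, because no tangent cone of a
noncollapsed limit is a half-space~\cite[6.2]{CC2}. So $Y$ is a flat
manifold.

By the first consequence above, $X$ is locally isometric to $Y$, and is
therefore a closed flat $n$-manifold. A sequence of closed $n$-manifolds
with a uniform lower Ricci bound that converges to a closed Riemannian
$n$-manifold is eventually diffeomorphic to it~\cite[A.1.12]{CC2}. This
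contradicts the choice of $M_i$.
\end{proof}

\small
\begin{thebibliography}{HHWZ26}

\bibitem[And92]{And}
M.~T. Anderson, \emph{Hausdorff perturbations of Ricci-flat manifolds and
the splitting theorem}, Duke Math. J. \textbf{68} (1992), 67--82.

\bibitem[BCW19]{BCW}
R.~H. Bamler, E.~Cabezas-Rivas, and B.~Wilking, \emph{The Ricci flow under
almost non-negative curvature conditions}, Invent. Math. \textbf{217}
(2019), 95--126.

\bibitem[Bes87]{Bes}
A.~L. Besse, \emph{Einstein manifolds}, Springer-Verlag, 1987.

\bibitem[Bur20]{Bur}
B.~L. Burdick, \emph{Metrics of positive Ricci curvature on the connected
sums of products with arbitrarily many spheres}, Ann. Global Anal. Geom.
\textbf{58} (2020), 433--476.

\bibitem[BW02]{BW1}
I.~Belegradek and G.~Wei, \emph{Metrics of positive Ricci curvature on
vector bundles over nilmanifolds}, Geom. Funct. Anal. \textbf{12} (2002),
56--72.

\bibitem[BW04]{BW2}
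I.~Belegradek and G.~Wei, \emph{Metrics of positive Ricci curvature on
bundles}, Int. Math. Res. Not. (2004), no.~57, 3079--3096.

\bibitem[Cai93]{Cai}
M.~Cai, \emph{A splitting theorem for manifolds of almost nonnegative Ricci
curvature}, Ann. Global Anal. Geom. \textbf{11} (1993), 373--385.

\bibitem[CC96]{CC1}
J.~Cheeger and T.~H. Colding, \emph{Lower bounds on Ricci curvature and the
almost rigidity of warped products}, Ann. of Math. \textbf{144} (1996),
189--237.

\bibitem[CC97]{CC2}
J.~Cheeger and T.~H. Colding, \emph{On the structure of spaces with Ricci
curvature bounded below. I}, J. Differential Geom. \textbf{46} (1997),
406--480.

\bibitem[CG72]{CG}
J.~Cheeger and D.~Gromoll, \emph{The splitting theorem for manifolds of
nonnegative Ricci curvature}, J. Differential Geom. \textbf{6} (1971),
119--128; \emph{On the structure of complete manifolds of nonnegative
curvature}, Ann. of Math. \textbf{96} (1972), 413--443.

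\bibitem[CN13]{CN}
T.~H. Colding and A.~Naber, \emph{Characterization of tangent cones of
noncollapsed limits with lower Ricci bounds and applications}, Geom. Funct.
Anal. \textbf{23} (2013), 134--148.

\bibitem[Col97]{Col}
T.~H. Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math.
\textbf{145} (1997), 477--501.

\bibitem[Gig13]{Gig}
N.~Gigli, \emph{The splitting theorem in non-smooth context},
arXiv:1302.5555.

\bibitem[HHWZ26]{HHWZ}
H.~Huang, X.-T. Huang, J.~Wang, and X.~Zhu, \emph{Fibrations, the first
Betti number, and almost nonnegative Ricci curvature}, arXiv:2605.24380.

\bibitem[KL16]{KL}
Y.~Kitabeppu and S.~Lakzian, \emph{Characterization of low dimensional
$RCD^*(K,N)$ spaces}, Anal. Geom. Metr. Spaces \textbf{4} (2016), 187--215.

\bibitem[KW90]{KW}
A.~Kasue and T.~Washio, \emph{Growth of equivariant harmonic maps and
harmonic morphisms}, Osaka J. Math. \textbf{27} (1990), 899--928.

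\bibitem[Men00]{Men}
X.~Menguy, \emph{Noncollapsing examples with positive Ricci curvature and
infinite topological type}, Geom. Funct. Anal. \textbf{10} (2000), 600--627.

\bibitem[Mos65]{Mos}
J.~Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math.
Soc. \textbf{120} (1965), 286--294.

\bibitem[Per97]{Per}
G.~Perelman, \emph{Construction of manifolds of positive Ricci curvature
with big volume and large Betti numbers}, Comparison geometry, MSRI Publ.,
vol.~30, Cambridge Univ. Press, 1997, pp.~157--163.

\bibitem[Rei23]{Rei}
P.~Reiser, \emph{Generalized surgery on Riemannian manifolds of positive
Ricci curvature}, Trans. Amer. Math. Soc. \textbf{376} (2023), 3397--3418.

\bibitem[Sim12]{Sim}
M.~Simon, \emph{Ricci flow of non-collapsed three manifolds whose Ricci
curvature is bounded from below}, J. Reine Angew. Math. \textbf{662} (2012),
59--94.

\bibitem[SW91]{SW}
Z.~Shen and G.~Wei, \emph{On Riemannian manifolds of almost nonnegative
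curvature}, Indiana Univ. Math. J. \textbf{40} (1991), 551--565.

\bibitem[Wei88]{Wei}
G.~Wei, \emph{Examples of complete manifolds of positive Ricci curvature
with nilpotent isometry groups}, Bull. Amer. Math. Soc. (N.S.) \textbf{19}
(1988), 311--313.

\bibitem[Yam88]{Y1}
T.~Yamaguchi, \emph{Manifolds of almost nonnegative Ricci curvature},
J. Differential Geom. \textbf{28} (1988), 157--167.

\bibitem[Yam91]{Y2}
T.~Yamaguchi, \emph{Collapsing and pinching under a lower curvature bound},
Ann. of Math. \textbf{133} (1991), 317--357.

\bibitem[Yun97]{Yun}
G.~Yun, \emph{A note on the fundamental groups of manifolds with almost
nonnegative curvature}, Proc. Amer. Math. Soc. \textbf{125} (1997),
1517--1522.

\end{thebibliography}
\end{document}
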